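\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\vol}{vol}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example*}{Example}

\begin{document}

\title[Bateman--Horn for linear forms and polynomials]{The Bateman--Horn conjecture for linear forms together with polynomials of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $P$ is an integer quadratic polynomial of rank at least three and $L_1,\ldots,L_m$ are affine forms, no two of them parallel, then we show that $P,L_1,\ldots,L_m$ are simultaneously prime as often as the Bateman--Horn conjecture predicts. The same holds when $P$ is a system of polynomials whose rank is large in terms of their number and degrees. In neither case is there any restriction on $m$. We also prove a local-global principle for prime values of $L_1,\ldots,L_m$ on almost every fibre of $P$. This extends theorems of Green, Tao and Ziegler, and of Hua.
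\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and new results}
The Bateman--Horn conjecture \cite{BH}, in its form for several variables (see \cite{DS}), predicts how often given polynomials are simultaneously prime. Two methods establish it for wide classes of polynomials. Higher order Fourier analysis handles any number of linear polynomials, no two of them parallel. The circle method handles nonlinear polynomials, provided that there are many more variables than polynomials. We prove the conjecture for the union of a system of each kind, with a number of variables that does not depend on the number of linear polynomials.

Let $P=(P_1,\ldots,P_R)$ be a system of polynomials in $\Z[x_1,\ldots,x_n]$, of degrees $d_1,\ldots,d_R$, and let $P_i^*$ be the homogeneous part of $P_i$ of degree $d_i$. The \emph{rank} of $P$ is the least codimension in $\C^n$ of a set $\{x\colon \sum_{d_i=k}c_i\nabla P_i^*(x)=0\}$, where $k\in\N$ and the $c_i\in\C$ in the sum are not all zero. (The empty set has infinite codimension.) For one quadratic polynomial this is the rank of its quadratic part. For $d\geq2$ and $R\geq1$ put
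$$
C(2,1)=3,\qquad C(d,R)=2R^2d^5(4d)^d\quad\text{otherwise}.
$$
Nonconstant affine forms have \emph{finite complexity} if no two of their linear parts are proportional. A \emph{box} is a product of compact intervals of positive length. We extend the von Mangoldt function to $\Z$ by $\Lambda(-y)=\Lambda(y)$ and $\Lambda(0)=0$.

\begin{theorem}\label{th:BH}
Let $P=(P_1,\ldots,P_R)$ have degrees in $[2,d]$ and rank at least $C(d,R)$. Let $m\in\N$, let $L_1,\ldots,L_m\colon\Z^n\to\Z$ be affine forms of finite complexity, and let $\B\subset\R^n$ be a box. Then for every $A>0$,
$$
\sum_{x\in\Z^n\cap X\B}\ \prod_{i=1}^R\Lambda(P_i(x))\prod_{j=1}^m\Lambda(L_j(x))
=\vol(\B)X^n\prod_p\beta_p+O\Bigl(\frac{X^n}{\log^AX}\Bigr),
$$
where
$$
\beta_p=\Bigl(1-\frac1p\Bigr)^{-R-m}p^{-n}\,\#\Bigl\{x\bmod p\colon p\nmid\prod_iP_i(x)\prod_jL_j(x)\Bigr\}
$$
and the product converges absolutely. In particular, if no $\beta_p$ vanishes, then there are infinitely many $x\in\Z^n$ for which all the $|P_i(x)|$ and $|L_j(x)|$ are prime.
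\end{theorem}

For example, for every $k$ there are infinitely many $(x,y,z)\in\N^3$ such that $x^2+y^2+z^2+1$ and all the numbers $ax+by+cz+1$, with $0\leq a,b,c\leq k$ and $\gcd(a,b,c)=1$, are prime.

Without the polynomials $P_i$, this is the theorem of Green, Tao and Ziegler \cite{GT,GT2,GTZ}, whose quantitative form \cite{Le} we use. The case of one polynomial and no linear forms was studied by Destagnol and Sofos \cite{DS}. When the $L_j$ are the coordinates, one can appeal to the work of Cook and Magyar \cite{CM} on prime solutions of systems of large rank; the number of variables needed there has since been reduced by Yamagishi \cite{Ya}, Liu and Zhao \cite{LZ}, and Diao and Yamagishi \cite{DY}. These arguments separate the variables into blocks that carry independent weights, which is impossible for many linear forms in general position. In two variables, Green and Sawhney \cite{GS} used Gowers norms to treat $x$, $y$, $x^2+ky^2$, and Achenjang and Woo \cite{AW} have recently built on their work to study linear forms together with a quadratic form. The method of \cite{GS} rests on factorization in a quadratic field. It belongs to rank two, which we do not treat.

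A related problem, in the spirit of Bourgain, Gamburd and Sarnak \cite{BGS}, is to make $L_1,\ldots,L_m$ prime on a fibre $P(x)=t$. For forms of equal degree and large rank, Magyar and Titichetrakun \cite{MT} obtained almost primes. We obtain primes on almost every fibre. Write $D=d_1+\cdots+d_R$, so that $P$ maps $X\B$ into a box containing $O(X^D)$ integer points.

\begin{theorem}\label{th:fibres}
Let $P$, $L_1,\ldots,L_m$ and $\B$ be as in Theorem~\ref{th:BH}. Consider the $t\in\Z^R$ for which $P(x)=t$ has a real solution in $X\B$ and, for every prime $p$, a solution in $\Z_p^n$ at which all the $L_j$ are units. For all but $o(X^D)$ of these $t$, there is a solution $x\in\Z^n\cap X\B$ with $|L_1(x)|,\ldots,|L_m(x)|$ all prime.
\end{theorem}

For $P=x_1^2+x_2^2+x_3^2$ and $L_j=x_j$, this is Hua's theorem \cite{Hua} that almost every admissible integer is a sum of three squares of primes. Theorem~\ref{th:fibres} extends it to every nondegenerate ternary form and every system of finite complexity.

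Both results are deduced from the next estimate. The Gowers norms are defined in Section~\ref{S:gowers}.

\begin{theorem}\label{th:control}
Let $P$ be as in Theorem~\ref{th:BH}, and let $\ell_1,\ldots,\ell_m\colon\Z^n\to\Z$ be pairwise nonproportional linear forms whose only common zero is $0$. There is $c>0$ such that for all $X\geq1$ and all $f_1,\ldots,f_m\colon\Z\to\C$ bounded by $1$ and supported in $[-X,X]$,
\begin{equation}\label{E:control}
\sum_{t\in\Z^R}\Bigl|\sum_{P(x)=t}\ \prod_{j=1}^mf_j(\ell_j(x))\Bigr|
\ll X^n\Bigl(\min_j\norm{f_j}_{U^{2^m}[X]}+\frac1X\Bigr)^c.
\end{equation}
\end{theorem}

Here the value $C(2,1)=3$ is best possible. Indeed, the Liouville function $\lambda$ is Gowers uniform, while $\lambda(x_1)\lambda(x_2)$ is constant on the fibres of $x_1x_2$.

\subsection{Strategy of the proof}
We follow the comparison method that Frantzikinakis, Host and Kra \cite{FHK} used for multiple recurrence along shifted primes. They bound a weighted average by a Gowers norm of the weight, through repeated use of the van der Corput inequality, and the bound is independent of the other functions present. The primes can then be replaced by a simple model without any knowledge of those functions. Theorem~\ref{th:control} plays the role of their Lemma~3.5, with an arbitrary bounded function of $P(x)$ in place of the ergodic data, and Proposition~\ref{P:compare} plays the role of their Proposition~3.6.

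The van der Corput inequality needs translations, and a fibre of $P$ may contain no line. We therefore cut the fibres into smaller cells and pass to the set of pairs of points that lie in the same cell, a finite version of the relative product of ergodic theory. For a suitable choice of cells this set is a union of planes. One plane contains a direction that annihilates any given linear form, and this is why $m$ is unrestricted. Once the weights on the linear forms have been replaced by trigonometric polynomials, classical tools finish the proofs.

\subsection{Further directions}
We do not prove Theorem~\ref{th:fibres} for every $t$. It would be natural to expect this when the rank is large, but our first use of the Cauchy--Schwarz inequality needs the sum over $t$. A test case is a single sphere, in a dimension that is fixed independently of $m$.

For quadratic polynomials of rank two, the analogue of Theorem~\ref{th:BH} includes the system $x$, $y$, $xy+2$. The example of the Liouville function shows that our method cannot reach it. Apart from $C(2,1)$, we have not tried to optimize the constants $C(d,R)$.

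\subsection{General conventions and notation}
We write $e(\theta)=e^{2\pi i\theta}$, $\T=\R/\Z$ and $[K]=\{1,\ldots,K\}$. The symbol $\E$ denotes an average and $\mathcal C$ denotes complex conjugation. For a real vector $x$, $|x|$ is its supremum norm and $\norm{x}$ is its distance to the integer lattice. Implied constants, as well as the positive constants $c$ and $C$, may depend on the polynomials, the linear forms, the box, and fixed exponents such as $A$ and $s$. They may change from line to line. We assume throughout that $X$ is large.

\section{Background}

\subsection{Gowers norms}\label{S:gowers}
For $f\colon\Z\to\C$ of finite support and $h\in\Z^s$, let $\Delta_hf(y)=\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(y+\omega\cdot h)$, where $|\omega|$ is the number of ones in $\omega$. For $s\geq2$ define
$$
\norm{f}_{U^s[X]}^{2^s}=X^{-s-1}\sum_{h\in\Z^s}\sum_y\Delta_hf(y)
=X^{-s-1}\sum_{h\in\Z^{s-1}}\Bigl|\sum_y\Delta_hf(y)\Bigr|^2.
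$$
We use the following standard facts (see \cite{GT,TV}). This norm is invariant under translation and under multiplication by $e(\theta y)$. If $f$ is supported in $[-X,X]$, it is comparable to the usual norm $U^s(\Z/N\Z)$ whenever $10X\leq N\ll X$, and
$$
\sup_\theta\Bigl|\frac1X\sum_yf(y)e(\theta y)\Bigr|\ll\norm{f}_{U^s[X]}\ll\norm{f}_{U^{s+1}[X]},
\qquad
\norm{f}_{U^s[X]}^{2^s}\ll\E_{|y|\leq X}|f(y)|^{2^s}.
$$
If $N$ is prime, $\psi_0,\ldots,\psi_s$ are pairwise nonproportional linear forms on $(\Z/N\Z)^2$, and $g_0,\ldots,g_s$ are bounded by $1$, then
\begin{equation}\label{E:gvn}
\Bigl|\E_{x\in(\Z/N\Z)^2}\prod_{i=0}^sg_i(\psi_i(x))\Bigr|\leq\min_i\norm{g_i}_{U^s(\Z/N\Z)}.
\end{equation}

\subsection{Uniformity of the von Mangoldt function}
Let
$$
\Lambda_z(y)=\prod_{p<z}\frac{p}{p-1}{\bf 1}_{p\nmid y},\qquad w(X)=\exp\bigl((\log X)^{1/10}\bigr).
$$
Note that $0\leq\Lambda_z\ll\log z$ for $z\geq 2$. Our one deep input is the following theorem. It relies on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, and sharpens results of \cite{GT,GT2,GTZ} and of Tao and Ter\"av\"ainen \cite{TT}. Its implied constant is ineffective.

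\begin{theorem}[Leng \cite{Le}]\label{T:Leng}
For all $s\geq2$ and $A>0$,
$$
\norm{(\Lambda-\Lambda_{w(X)}){\bf 1}_{[1,X]}}_{U^s[X]}\ll\log^{-A}X.
$$
\end{theorem}

The same bound holds with any interval $I\subset[-X,X]$ in place of $[1,X]$. Indeed, both functions are even and vanish at $0$, and the Fourier transform of ${\bf 1}_I$ has $L^1(\T)$ norm $O(\log X)$.

We need a second model, due to Heath-Brown \cite{HB}. Put
$$
\xi_p(y)=\frac{p}{p-1}{\bf 1}_{p\nmid y}-1=-\frac1{p-1}\sum_{a=1}^{p-1}e(ay/p),
\qquad \xi_q=\prod_{p\mid q}\xi_p,\qquad \Theta_z=\sum_{q<z}\xi_q,
$$
where $q$ is squarefree. Thus $\Theta_z$ is a trigonometric polynomial whose coefficients have total modulus at most $z$. Closely related forms of the next lemma appear in \cite{TT} and \cite{KMTT}.

\begin{lemma}\label{L:models}
Let $s\geq2$, $K\in\N$, $2\leq z\leq z'\leq w(X)$, and let $I\subset[-X,X]$ be an interval. Then
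$$
\norm{(\Lambda_{z'}-\Theta_z){\bf 1}_I}_{U^s[X]}\ll z^{-c},\qquad
\E_{|y|\leq X}|\Theta_z(y)|^K\ll(\log 2z)^{O_K(1)}.
$$
In particular, $\norm{(\Lambda_{z'}-\Lambda_z){\bf 1}_I}_{U^s[X]}\ll z^{-c}$.
\end{lemma}

\begin{proof}
In this proof $q$ runs over products of distinct primes less than $z'$, and $\Omega(q)$ is the number of its prime factors. Then $\Lambda_{z'}=\sum_q\xi_q$. We have $|\xi_p|\leq1$, and the means of $\xi_p$ and $|\xi_p|$ over a period are $0$ and $2/p$.

Let $k=\lceil\log^{1/2}X\rceil$. If $q<z$ then $\Omega(q)<k$, and if $\Omega(q)\leq k$ then $q=X^{o(1)}$. So when we expand a product of boundedly many sums over such $q$, we may replace the average of each term by its mean over a full period, at a total cost of $X^{-1+o(1)}$. The mean of $(1+2|\xi_p|)^K$ is $1+O_K(1/p)$, and $\sum_{q<z}|\xi_q|\leq\prod_{p<z}(1+|\xi_p|)$. This gives the moment bound.

Write $\Lambda_{z'}-\Theta_z=a+b$, where $a$ collects the terms with $q\geq z$ and $\Omega(q)<k$, and $b$ those with $\Omega(q)\geq k$. Group the terms of $b$ according to their $k$ smallest prime factors. Since any product of distinct factors $1+\xi_p$ with $p<z'$ lies in $[0,C\log z']$, we get
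$$
|b|\ll\log z'\sum_{\Omega(q)=k}|\xi_q|,\qquad\text{and}\qquad
\sum_{\Omega(q)=k}|\xi_q|\leq2^{-k}\prod_{p<z'}(1+2|\xi_p|).
$$
Use the first bound, pass to full periods, and then use the second. This gives $\E_{|y|\leq X}|b(y)|^{2^s}\ll2^{-k}\log^CX\ll1/z$, which disposes of $b$.

The expression $\norm{a{\bf 1}_I}_{U^s[X]}^{2^s}$ is a normalized sum over the lattice points of a convex body. Up to $X^{-1+o(1)}$, it is a bounded multiple of
$$
\sum_{(q_\omega)}\ \prod_p\ \E_{y,h\bmod p}\prod_{\omega\colon p\mid q_\omega}\xi_p(y+\omega\cdot h),
$$
where each $q_\omega$ runs over the indices in $a$. The factor at $p$ vanishes if $p$ divides exactly one $q_\omega$. If $p$ divides at least two of them, then it has modulus at most $4/p^2$, because two vertices of a cube are independent modulo $p$. Sorting by the least common multiple $q\geq z$ of the $q_\omega$, we bound the sum by $\sum_{q\geq z}C^{\Omega(q)}q^{-2}\ll z^{-1/2}$.
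\end{proof}

\subsection{Exponential sums}
The two lemmas below are versions of estimates of Birch \cite{Bi} and, for differing degrees, of Schmidt \cite{Sch} and Browning and Heath-Brown \cite{BHB}. We include proofs because we need some uniformity and no logarithmic losses. We use Davenport's shrinking lemma \cite[Lemma~12.6]{Da}: if $\gamma$ is a real symmetric $n\times n$ matrix, $Y\geq2$, $0<\varepsilon\leq1/Y$ and $0<\tau\leq1$, then
$$
\#\{h\in\Z^n\colon|h|<Y,\ \norm{\gamma h}<\varepsilon\}\ll_n\tau^{-n}\#\{h\in\Z^n\colon|h|<\tau Y,\ \norm{\gamma h}<\tau\varepsilon\}.
$$

\begin{lemma}\label{L:Birch}
Let $G=(G_1,\ldots,G_r)$ be integer forms of degree $k\geq2$ and rank at least $\rho\geq r$, and put $\kappa=r(k-1)2^{k-1}/(\rho-r+1)$. Let $\phi$ lie in a fixed bounded subset of $C_c^\infty(\R^n)$, let $g$ be any real polynomial of degree less than $k$, and let $Y\geq1$ and $0<\delta\leq1$. If
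$$
\Bigl|\sum_{y\in\Z^n}\phi(y/Y)e(\alpha\cdot G(y)+g(y))\Bigr|\geq\delta Y^n,
$$
then there is a positive integer $q\ll\delta^{-\kappa}$ with $\norm{q\alpha}\ll\delta^{-\kappa}Y^{-k}$.
\end{lemma}

\begin{proof}
For $h=(h_1,\ldots,h_{k-1})\in(\Z^n)^{k-1}$ let $\Gamma_i(h)=\nabla\partial_{h_1}\cdots\partial_{h_{k-1}}G_i\in\Z^n$, and let $\Gamma(h)=\sum_i\alpha_i\Gamma_i(h)$. Differencing $k-1$ times and applying Poisson summation gives
$$
\delta^{2^{k-1}}Y^{(k-1)n}\ll\sum_{|h|\leq CY}(1+Y\norm{\Gamma(h)})^{-n-1},
$$
with $C\geq1$. Put $Y_1=3CY$ and cut $\T^n$ into $O(Y^n)$ equal cubes of side less than $1/Y_1$. Since $\Gamma$ is linear in $h_{k-1}$, taking differences within each cube bounds the sum by a constant times $\#\{|h|<Y_1\colon\norm{\Gamma(h)}<1/Y_1\}$. We shrink each $h_j$ in turn and find, for $1\leq H\leq Y$, that
$$
\#\{|h|<H\colon\norm{\Gamma(h)}<H^{k-1}Y^{-k}\}\gg\delta^{2^{k-1}}H^{(k-1)n}.
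$$
For nonzero $(c_i)\in\C^r$, the cone $\sum_ic_i\Gamma_i(h)=0$ meets the diagonal in a copy of the set $\sum_ic_i\nabla G_i=0$, and so has codimension at least $\rho$. Hence the $h$ for which the $\Gamma_i(h)$ are linearly dependent form a variety of codimension at least $\rho-r+1$. It has $O(H^{(k-1)n-\rho+r-1})$ integer points with $|h|<H$.

Let $H$ be a large constant times $\delta^{-2^{k-1}/(\rho-r+1)}$. If $H\leq Y$, then the $\Gamma_i(h)$ are independent for one of the $h$ counted above. Let $q$ be the modulus of a nonzero $r\times r$ minor of these vectors. Then $q\ll H^{r(k-1)}$, and $\norm{q\alpha}\ll H^{r(k-1)}Y^{-k}$ by Cramer's rule. If $H>Y$, then Dirichlet's theorem supplies such a $q$, because $(r+1)(k-1)\geq k$.
\end{proof}

Now let $\Phi=(\Phi_1,\ldots,\Phi_r)$ be integer polynomials of degrees $k_i\in[1,d]$, where $d\geq2$, and let $E=k_1+\cdots+k_r$. Fix $\phi\in C_c^\infty(\R^n)$, and put
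$$
S_\theta(\alpha)=X^{-n}\sum_{x\in\Z^n}\phi(x/X)e(\alpha\cdot\Phi(x)+\theta\cdot x).
$$
Let $\M(Q)$ be the set of $\alpha\in\T^r$ for which some positive integer $q\leq Q$ satisfies $\norm{q\alpha_i}\leq QX^{-k_i}$ for all $i$. Its measure is $O(Q^{r+1}X^{-E})$.

\begin{lemma}\label{L:Weyl}
Suppose that either
\begin{enumerate}
\item[(a)] $\Phi$ has rank at least $r+2r^2(d-1)(4d)^d$, and $\gamma=1/(2r+2)$; or
\item[(b)] $\Phi$ is one quadratic polynomial of rank at least $3$, and $\gamma=2/3$.
\end{enumerate}
Let $\theta\in\T^n$, with $\theta=0$ if some $k_i$ equals $1$. If $0<\delta\leq1$ and $|S_\theta(\alpha)|\geq\delta$, then $\alpha\in\M(C\delta^{-\gamma})$. Moreover
\begin{equation}\label{E:moment}
\int_{\T^r}|S_\theta(\alpha)|^{3/2}\,d\alpha\ll X^{-E}.
\end{equation}
The constants do not depend on $\theta$. In case {\rm (a)} we also have
\begin{equation}\label{E:upper}
\sup_{\tau\in\Z^r}\#\{x\in\Z^n\colon|x|\leq X,\ \Phi(x)=\tau\}\ll X^{n-E}.
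\end{equation}
\end{lemma}

\begin{proof}
In case (b) the first assertion is Lemma~\ref{L:Birch}. In case (a), that lemma applies to the $\Phi_i^*$ of any one degree $k\geq2$, with an exponent at most $\kappa:=(4r)^{-1}(2d)^{-d}$. Its conclusion holds with this exponent for $k=1$ as well, by Poisson summation and Cramer's rule, since the $\Phi_i^*$ of degree $1$ are linearly independent.

Put $Q_{d+1}=1$ and $Q_k=C_k\delta^{-\kappa}Q_{k+1}^{2d}$, with suitable constants $C_k\geq 1$. We show by downward induction that some $q\leq Q_k$ has $\norm{q\alpha_i}\leq Q_kX^{-k_i}$ whenever $k_i\geq k$. Let $q\leq Q:=Q_{k+1}$ be given by the previous step. If $Q^2>X$, or if no $k_i$ equals $k$, there is nothing to prove. Otherwise let $Y=X/(qQ)\geq1$, and fix a nonnegative $\psi\in C_c^\infty(\R^n)$ that equals $1$ on $[-1,1]^n$. Summing over $x_0\in\Z^n$ shows that for some $|x_0|\ll X$,
$$
\Bigl|\sum_y\psi(y/Y)\,\phi\Bigl(\frac{x_0+qy}{X}\Bigr)e\bigl(\alpha\cdot\Phi(x_0+qy)+q\theta\cdot y\bigr)\Bigr|\gg\delta Y^n.
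$$
If $k_i>k$, write $\alpha_i=a_i/q+\alpha_i'$ with $|\alpha_i'|\leq QX^{-k_i}$. The factor $e(a_i\Phi_i(x_0+qy)/q)$ is constant. The factor $e(\alpha_i'\Phi_i(x_0+qy))$, as a function of $y/Y$, has bounded derivatives of each order, so we absorb it into the weight. The remaining phase is $q^k\sum_{k_i=k}\alpha_i\Phi_i^*(y)$ plus terms of lower degree. We obtain $q'\ll\delta^{-\kappa}$ with $\norm{q'q^k\alpha_i}\ll\delta^{-\kappa}Q^{2k}X^{-k}$ when $k_i=k$. The integer $q'q^k$ completes the inductive step. Finally, $Q_1\ll\delta^{-(2d)^d\kappa}\leq\delta^{-\gamma}$.

It follows that $\{|S_\theta|\geq\delta\}$ has measure $O(\delta^{-1/2}X^{-E})$ in case (a) and $O(\delta^{-4/3}X^{-E})$ in case (b). Summing over dyadic $\delta$ gives \eqref{E:moment}. In case (a) it also gives $\int|S_0|\ll X^{-E}$, and \eqref{E:upper} follows on taking $\phi=\psi$.
\end{proof}

\section{Comparing sums on fibres}

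\subsection{The van der Corput operation}
We record the effect of $m-1$ van der Corput steps, each of which removes one function. Given $K\in\N$, elements $b_2,\ldots,b_m$ of an abelian group, and a function $F$ on that group, define
$$
\square F(x)=\E_{k^0,k^1\in[K]^{m-1}}\prod_{\omega\in\{0,1\}^{m-1}}\mathcal C^{|\omega|}F\Bigl(x+\sum_{j=2}^mk_j^{\omega_j}b_j\Bigr).
$$
This is an average of squared moduli, and so is nonnegative.

\begin{lemma}\label{L:vdc}
Let $Z$ be a subset of the group that is invariant under translation by $\pm b_2,\ldots,\pm b_m$. Let $F_1,\ldots,F_m$ be bounded by $1$, with $F_j$ invariant under translation by $b_j$ for $j\geq2$. Suppose that $F_1\cdots F_m$ is supported in a finite set $J$, and let $J'=J-\{\sum_jk_jb_j\colon k\in[K]^{m-1}\}$. Then
$$
\Bigl|\sum_{x\in Z}F_1(x)\cdots F_m(x)\Bigr|\leq\sum_{x\in Z\cap J'}\bigl(\square F_1(x)\bigr)^{2^{1-m}}.
$$
\end{lemma}

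\begin{proof}
The sum on the left equals $\sum_{x\in Z\cap J'}\E_{k\in[K]^{m-1}}\prod_iF_i(x+\sum_jk_jb_j)$. For $i\geq2$, the $i$th factor does not depend on $k_i$. Apply the Cauchy--Schwarz inequality $m-1$ times to the inner average, duplicating $k_2,\ldots,k_m$ in turn.
\end{proof}

\subsection{Derivatives along a plane}
Given $u,v\in\Z^n$, let $\Phi_{u,v}$ be the system of directional derivatives
$$
\partial_u^a\partial_v^bP_i,\qquad 1\leq i\leq R,\quad a,b\geq0,\quad a+b<d_i.
$$
Its fibres refine those of $P$. The derivatives with $a+b\geq d_i$ are constant, so Taylor's formula gives
\begin{equation}\label{E:invariance}
\Phi_{u,v}(x)=\Phi_{u,v}(x')\ \Longrightarrow\ \Phi_{u,v}(x+h)=\Phi_{u,v}(x'+h)\quad\text{for all }h\in\Z u+\Z v.
\end{equation}
For a generic plane, little rank is lost.

\begin{lemma}\label{L:polar}
Let $\ell$ be a nonzero linear form, and let $r=1+\sum_i\binom{d_i+1}{2}$. Suppose that all $d_i\geq2$ and that $P$ has rank at least $\rho>r$. For $(u,v)$ outside a proper subvariety of $\C^{2n}$, each $\partial_u^a\partial_v^bP_i$ in $\Phi_{u,v}$ has degree $d_i-a-b$, and the system $(\Phi_{u,v},\ell)$ has rank at least $\rho-r$.
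\end{lemma}

\begin{proof}
Fix $k\geq1$. Let $G_{\bf c}(x;u,v)$ be the combination, with coefficient vector ${\bf c}\neq0$, of the forms $\partial_u^a\partial_v^bP_i^*$ with $d_i-a-b=k$, together with $\ell$ if $k=1$. We claim that the set $\{\nabla_xG_{\bf c}=0\}\subset\C^{3n}$ has codimension at least $\rho$.

If only $\ell$ occurs in $G_{\bf c}$, the set is empty. Otherwise let $d'$ be the largest degree of a $P_i$ that occurs. The equations have total degree at most $d'-1$ in $(x,u,v)$. Keeping only their terms of degree $d'-1$ gives a cone whose dimension is at least that of the original set, as one sees by taking the projective closure. By Euler's identity, this cone meets the subspace $u=\lambda x$, $v=\mu x$ in the set where
$$
\sum_{d_i=d'}\Bigl(\sum_{a+b=d'-k}c_{i,a,b}\lambda^a\mu^b\Bigr)\nabla P_i^*(x)=0.
$$
For suitable $\lambda,\mu\in\C$ the combination is nontrivial, so this intersection has dimension at most $n-\rho$. Every component of the cone contains the origin, and the claim follows.

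The variety of all $([{\bf c}],x,u,v)$ with $\nabla_xG_{\bf c}=0$ thus has dimension less than $3n-\rho+r$. Its fibre over a generic $(u,v)$ has dimension less than $n-\rho+r$. For such $(u,v)$ and every ${\bf c}\neq0$, the set $\{x\colon\nabla_xG_{\bf c}=0\}$ has codimension greater than $\rho-r$. In particular $G_{\bf c}\neq0$, which gives the assertion about degrees.
\end{proof}

\subsection{Controlling sums on fibres}
In this subsection we prove Theorem~\ref{th:control}. By symmetry, we may assume that the minimum in \eqref{E:control} is attained at $j=1$. Write $\Sigma$ for the left side of \eqref{E:control}, and put $W(x)=\prod_jf_j(\ell_j(x))$. This function is supported in $|x|\leq C_0X$ for a constant $C_0\geq1$. We first describe the idea in a simple case.

\begin{example*}
Let $P(x)=x\cdot x$, with $n$ large. No sphere contains a line, so Lemma~\ref{L:vdc} cannot be applied to a fibre. Cut each sphere into cells by also fixing $u\cdot x$ and $v\cdot x$. There are $O(X^4)$ cells that meet the support of $W$, so
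$$
\Sigma^2\ll X^4\sum_{x\sim x'}W(x)\overline{W(x')},
$$
where $x\sim x'$ means that the points share a cell. If $x\sim x'$ and $h\in\Z u+\Z v$, then $x+h$ and $x'+h$ usually lie on a new sphere, but they again share a cell. Lemma~\ref{L:vdc} therefore applies to the pairs, and it removes $f_2,\ldots,f_m$. What remains depends only on $\ell_1(x)$ and $\ell_1(x')$. Each cell is a sphere of large dimension, so these two numbers are spread out, and averaging over them produces a Gowers norm of $f_1$.
\end{example*}

The next lemma carries this out for all systems of large rank.

\begin{lemma}\label{L:high}
If $(d,R)\neq(2,1)$, then $\Sigma\ll X^n\norm{f_1}_{U^m[X]}$.
\end{lemma}

\begin{proof}
The number $r$ of Lemma~\ref{L:polar} is at most $Rd^2$, and so
$$
C(d,R)-r\geq r+2r^2(d-1)(4d)^d.
$$
Since $\Z^{2n}$ is Zariski dense, we can fix $u,v\in\Z^n$ such that $(\Phi_{u,v},\ell_1)$ satisfies condition (a) of Lemma~\ref{L:Weyl}, and the $\ell_j$ are pairwise nonproportional on $\Z u+\Z v$. For $j\geq2$ let $b_j=\ell_j(v)u-\ell_j(u)v$. Then $\ell_j(b_j)=0$ and $a_j:=\ell_1(b_j)\neq0$.

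Let $E$ be the sum of the degrees in $\Phi_{u,v}$, and let $Z$ be the set of pairs $(x,x')\in\Z^{2n}$ with $\Phi_{u,v}(x)=\Phi_{u,v}(x')$. The map $\Phi_{u,v}$ takes $O(X^E)$ values on the support of $W$. By the triangle and Cauchy--Schwarz inequalities,
$$
\Sigma^2\ll X^E\sum_{(x,x')\in Z}\ \prod_{j=1}^mF_j(x,x'),\qquad F_j(x,x')=f_j(\ell_j(x))\overline{f_j(\ell_j(x'))}.
$$
By \eqref{E:invariance}, Lemma~\ref{L:vdc} applies with the translations $(b_j,b_j)$ and $K=\lceil X\rceil$. We have $\square F_1(x,x')=B(\ell_1(x),\ell_1(x'))$, where
$$
B(y,y')=\E_{k^0,k^1}\,g_{k^0,k^1}(y)\overline{g_{k^0,k^1}(y')},\qquad
g_{k^0,k^1}(y)=\prod_\omega\mathcal C^{|\omega|}f_1\Bigl(y+\sum_{j=2}^ma_jk_j^{\omega_j}\Bigr),
$$
and $B\geq0$ on $\Z^2$.

Given $y$ and $y'$, we count the pairs $(x,x')\in Z$ of size $O(X)$ with $\ell_1(x)=y$ and $\ell_1(x')=y'$. There are $O(X^{n-1})$ choices for $x$. For each of them there are $O(X^{n-E-1})$ choices for $x'$, by \eqref{E:upper} for the system $(\Phi_{u,v},\ell_1)$. Hence, by H\"older's inequality,
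$$
\Sigma^2\ll X^{2n-2}\sum_{|y|,|y'|\ll X}B(y,y')^{2^{1-m}}\ll X^{2n}\Bigl(X^{-2}\sum_{y,y'\in\Z}B(y,y')\Bigr)^{2^{1-m}}.
$$
The vector $(a_j(k_j^1-k_j^0))_j$ takes each value with probability at most $K^{1-m}$. Therefore
$$
\sum_{y,y'}B(y,y')\leq K^{1-m}\sum_{h\in\Z^{m-1}}\Bigl|\sum_y\Delta_hf_1(y)\Bigr|^2\leq X^2\norm{f_1}_{U^m[X]}^{2^m},
$$
and the lemma follows.
\end{proof}

In rank three these cells are too small. We use residue classes instead, and let the plane depend on the difference $x'-x$.

\begin{lemma}\label{L:three}
Estimate \eqref{E:control} holds if $P$ is one quadratic polynomial of rank at least $3$.
\end{lemma}

\begin{proof}
Fix a sublattice of rank $3$ on which $P^*$ is nondegenerate and the $\ell_j$ are pairwise nonproportional. The support of $W$ meets $O(X^{n-3})$ of its cosets. Restricting to a coset translates the $f_j$ by $O(X)$, and turns $P$ into an integer polynomial with a fixed quadratic part and with linear coefficients $O(X)$. After enlarging $X$ by a constant factor, it thus suffices to treat $n=3$ uniformly over such polynomials. Let $\mathsf H$ be the Hessian matrix of $P$, which is fixed and invertible. We regard the $\ell_j$ as vectors in $\Z^3$.

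Let $\eta=\norm{f_1}_{U^{2^m}[X]}$. We may assume that $0<\eta\leq1$. Put
$$
M=\lfloor\min(\eta^{-1/2},X^{1/4})\rfloor,\qquad T=M^{2^{-m}},\qquad V=2C_0X/M.
$$
Cut each fibre of $P$ into residue classes modulo $M$. The class of $x$ determines $P(x)$ modulo $M$, so $O(M^3\cdot X^2/M)$ cells meet the support of $W$. Hence
\begin{equation}\label{E:cells}
\Sigma^2\ll M^2X^2\sum_{|v|\leq V}|\Sigma_v|,\qquad \Sigma_v=\sum_{x\in Z_v}W(x)\overline{W(x+Mv)},
\end{equation}
where $Z_v=\{x\in\Z^3\colon P(x+Mv)=P(x)\}$. The term $v=0$ contributes $O(M^2X^5)=O(X^6/M)$ to this bound.

For $v\neq0$, the set $Z_v$ is empty or a coset of the lattice $\{x\in\Z^3\colon\mathsf Hv\cdot x=0\}$. For a nonzero integer vector $u$, write $\langle u\rangle=|u|/\gcd(u)$. The lattice has covolume comparable to $\langle\mathsf Hv\rangle$, and hence to $\langle v\rangle$. So
\begin{equation}\label{E:trivial}
|\Sigma_v|\ll X+X^2/\langle v\rangle\ll X^2/\langle v\rangle.
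\end{equation}
The lattice contains the cross products $b_j(v)=\mathsf Hv\times\ell_j$, which have size $O(V)$ and satisfy $\ell_j(b_j(v))=0$.

Call $v\neq0$ \emph{bad} if $b_1(v)=0$ or $\langle b_1(v)\rangle\leq V/T$, and \emph{good} otherwise. The vector $b_1(v)$ lies in the plane orthogonal to $\ell_1$, and takes each value $O(V)$ times. Summing over the primitive vectors $u$ of this plane, the number of bad $v$ is
$$
\ll V\Bigl(1+\sum_{|u|\leq V/T}V/|u|\Bigr)\ll V^3/T.
$$
The bad $v$ with $\langle v\rangle>VT^{-1/2}$ therefore contribute $O(V^2T^{-1/2})$ to $\sum_v1/\langle v\rangle$. All the $v$ with $\langle v\rangle\leq VT^{-1/2}$ contribute
$$
\ll\sum_{u\in\Z^3,\ 0<|u|\leq VT^{-1/2}}V/|u|^2\ll V^2T^{-1/2}.
$$
By \eqref{E:trivial}, the bad $v$ contribute $O(X^6T^{-1/2})$ to \eqref{E:cells}.

For good $v$ we apply Lemma~\ref{L:vdc} to $\Sigma_v$, with the translations $b_2(v),\ldots,b_m(v)$, with $K=M$, and with $F_j(x)=f_j(\ell_j(x))\overline{f_j(\ell_j(x+Mv))}$. The set $J'$ lies in $|x|\ll X$. Put
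$$
\lambda_j(v)=\ell_1(b_j(v))=\mathsf Hv\cdot(\ell_j\times\ell_1),
$$
which for $j\geq2$ is a nonzero linear form in $v$. Then $\square F_1(x)=B_v(\ell_1(x))$, where
$$
B_v(y)=\E_{k^0,k^1\in[M]^{m-1}}\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}f_1\Bigl(y+\omega_1M\ell_1(v)+\sum_{j=2}^mk_j^{\omega_j}\lambda_j(v)\Bigr).
$$
This is nonnegative for all $v$ and $y$. The points of $Z_v$ with a given value of $\ell_1$ lie on a line in the direction $b_1(v)$. As $v$ is good, $O(1+XT/V)=O(TM)$ of them have size $O(X)$. By H\"older's inequality and the bound $MV\ll X$, the good $v$ contribute to \eqref{E:cells} at most a constant times
\begin{equation}\label{E:good}
TX^6\,\mathcal E^{2^{1-m}},\qquad\text{where}\quad\mathcal E=\frac1{V^3X}\sum_{|v|\leq V}\sum_{y\in\Z}B_v(y).
\end{equation}

Fix $v^*\in\Z^3$ at which $\ell_1,\lambda_2,\ldots,\lambda_m$ are all nonzero. Split the cube $|v|\leq V$ into $O(V^2)$ progressions $\{v_0+hv^*\colon h\in I\}$, with $I\subset[0,2V]$ an interval. For fixed $k^0$, $k^1$ and $v_0$, the sum over $y$ and $h$ has the form
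\begin{equation}\label{E:pattern}
\sum_{y,h\in\Z}{\bf 1}_I(h)\prod_{\omega\in\{0,1\}^m}g_\omega(y+a_\omega h),\qquad
a_\omega=\omega_1M\ell_1(v^*)+\sum_{j=2}^mk_j^{\omega_j}\lambda_j(v^*),
\end{equation}
where each $g_\omega$ is a translate of $f_1$ or $\overline{f_1}$ by $O(X)$.

The $a_\omega$ are distinct except for a proportion $O(1/M)$ of the pairs $(k^0,k^1)$. For the exceptional pairs we bound \eqref{E:pattern} by $O(XV)$. For the others, note that $|a_\omega|\ll M$ and $|a_\omega h|\ll X$. If $N$ is a prime whose size is a sufficiently large constant times $X$, then \eqref{E:pattern} is unchanged when computed modulo $N$. The $2^m+1$ forms $h$ and $y+a_\omega h$ are pairwise nonproportional modulo $N$, so \eqref{E:gvn} bounds the sum by $O(X^2\eta)$. Thus
$$
\mathcal E\ll1/M+M\eta\ll1/M.
$$
Inserting this into \eqref{E:good} and collecting the three contributions, we get
$$
\Sigma^2\ll X^6(M^{-1}+T^{-1/2}+T^{-1})\ll X^6M^{-2^{-m-1}}.\qedhere
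$$
\end{proof}

Lemmas~\ref{L:high} and~\ref{L:three} together prove Theorem~\ref{th:control}.

\subsection{Comparing the primes with their models}
From now on $P$, $L_1,\ldots,L_m$ and $\B$ are as in Theorem~\ref{th:BH}. For $f\colon\Z\to\R$ and $t\in\Z^R$, let
$$
N(f;t)=\sum_{x\in\Z^n\cap X\B,\ P(x)=t}\ \prod_{j=1}^mf(L_j(x)),
$$
and define
$$
\operatorname{dist}(f,f')=X^{-n}\sum_{t\in\Z^R}|N(f;t)-N(f';t)|.
$$

\begin{proposition}\label{P:compare}
There is $c>0$ such that for all $A>0$ and $2\leq z\leq w(X)$,
$$
\operatorname{dist}(\Lambda,\Lambda_z)+\operatorname{dist}(\Lambda,\Theta_z)\ll z^{-c}+\log^{-A}X.
$$
\end{proposition}

\begin{proof}
Let $s=2^{m+n}$, and let $X'$ be a large constant times $X$. Suppose that $f$ and $f'$ are bounded by $T\geq1$ on $[-X',X']$, and that $\norm{(f-f'){\bf 1}_I}_{U^s[X']}\leq\eta$ for every interval $I\subset[-X',X']$. We claim that
\begin{equation}\label{E:dist}
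\operatorname{dist}(f,f')\ll T^m(\eta+1/X)^{c}.
\end{equation}
To see this, list the linear parts of the $L_j$, followed by the coordinates that are not proportional to any of them. The condition $x\in X\B$ can be expressed by restricting each listed form to an interval. Replace $f$ by $f'$ one factor at a time, and apply Theorem~\ref{th:control} to each of the $m$ differences. This gives \eqref{E:dist}.

If $z\leq z'\leq\min(z^2,w(X'))$, then \eqref{E:dist} and Lemma~\ref{L:models} give $\operatorname{dist}(\Lambda_z,\Lambda_{z'})\ll(\log 2z)^mz^{-c}$. Summing along $z,z^2,z^4,\ldots$, we get $\operatorname{dist}(\Lambda_z,\Lambda_{w(X')})\ll z^{-c}$. By \eqref{E:dist} and Theorem~\ref{T:Leng}, we also have $\operatorname{dist}(\Lambda,\Lambda_{w(X')})\ll\log^{-A}X$. This proves the bound for $\Lambda_z$.

It remains to bound $\operatorname{dist}(\Lambda_z,\Theta_z)$. Fix a small $\varepsilon>0$, and let $\Theta'$ equal $\Theta_z$ where $|\Theta_z|\leq z^\varepsilon$ and $0$ elsewhere. The moment bound of Lemma~\ref{L:models}, used with a large exponent, shows that
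$$
\E_{|y|\leq X'}|\Theta_z(y)-\Theta'(y)|^K\ll_{K,\varepsilon}z^{-K}
$$
for every $K\in\N$. Each $L_j$ takes any given value $O(X^{n-1})$ times on $\Z^n\cap X\B$, so H\"older's inequality gives $\operatorname{dist}(\Theta_z,\Theta')\ll z^{-1/2}$. We also get $\norm{(\Lambda_z-\Theta'){\bf 1}_I}_{U^s[X']}\ll z^{-c}$. By \eqref{E:dist}, $\operatorname{dist}(\Lambda_z,\Theta')\ll z^{m\varepsilon-c}$ with $c$ independent of $\varepsilon$. This suffices if $\varepsilon$ is small.
\end{proof}

\section{Proof of the main results}

In this section $S_\theta$ and $\M(Q)$ refer to the system $\Phi=P$. It satisfies condition (a) or (b) of Lemma~\ref{L:Weyl}, with $E=D$, and every $\theta$ is allowed.

\subsection{Proof of Theorem~\ref{th:BH}}
Write
$$
\mathcal S(g,f)=X^{-n}\sum_{t\in\Z^R}g(t_1)\cdots g(t_R)N(f;t),
$$
so that we have to evaluate $\mathcal S(\Lambda,\Lambda)$. Let $w=w(X)$ and $z=\log^BX$, with $B$ large in terms of $A$. The values $\Lambda(t_i)$ and $\Lambda_w(t_i)$ that occur are $O(\log X)$, so Proposition~\ref{P:compare} gives
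\begin{equation}\label{E:swap1}
|\mathcal S(\Lambda,\Lambda)-\mathcal S(\Lambda,\Theta_z)|+|\mathcal S(\Lambda_w,\Theta_z)-\mathcal S(\Lambda_w,\Lambda_w)|\ll\log^{-A}X.
\end{equation}

We next show that
\begin{equation}\label{E:swap2}
|\mathcal S(\Lambda,\Theta_z)-\mathcal S(\Lambda_w,\Theta_z)|\ll\log^{-A}X.
\end{equation}
Fix $\phi\in C_c^\infty(\R^n)$ that is nonnegative and equals $1$ on $\B$. Choose $C$ so that $|P_i(x)|\leq CX^{d_i}$ whenever $\phi(x/X)\neq0$. Let $G(t)=\prod_i\Lambda(t_i)-\prod_i\Lambda_w(t_i)$ if $|t_i|\leq CX^{d_i}$ for all $i$, and let $G(t)=0$ otherwise. Put $\widehat G(\alpha)=\sum_tG(t)e(-\alpha\cdot t)$. We telescope the difference of products, and apply Theorem~\ref{T:Leng} and Lemma~\ref{L:models} at the scales $CX^{d_i}$. Together with Parseval's identity, this gives
$$
\sup_\alpha|\widehat G(\alpha)|\ll X^D\log^{-A'}X,\qquad\int|\widehat G|^2\ll X^D\log^{2R}X
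$$
for every $A'$. By H\"older's inequality and \eqref{E:moment}, uniformly in $\theta$,
\begin{align*}
X^{-n}\Bigl|\sum_x\phi(x/X)e(\theta\cdot x)G(P(x))\Bigr|
&=\Bigl|\int\widehat G\,S_\theta\Bigr|
\leq\Bigl(\int|\widehat G|^3\Bigr)^{1/3}\Bigl(\int|S_\theta|^{3/2}\Bigr)^{2/3}\\
&\ll(\log X)^{(2R-A')/3}.
\end{align*}
The function ${\bf 1}_{X\B}(x)\prod_j\Theta_z(L_j(x))$ on $\Z^n$ is an integral of characters $e(\theta\cdot x)$ against a measure of total variation $O(z^m\log^nX)$. Taking $A'$ large in terms of $A$ and $B$ proves \eqref{E:swap2}.

It remains to evaluate $\mathcal S(\Lambda_w,\Lambda_w)$. If $P_i^*$ were a product of two nonconstant complex forms, then its gradient would vanish on a set of codimension at most $2$. So the $P_i$ are absolutely irreducible, and no two of the $P_i$ and $L_j$ are proportional. Let $\varrho(q)$ be the proportion of $x$ modulo $q$ for which $q$ divides $\prod_iP_i(x)\prod_jL_j(x)$. The Lang--Weil estimate gives $\varrho(p)=(R+m)/p+O(p^{-3/2})$, and hence $\beta_p=1+O(p^{-3/2})$.

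If some $\beta_p$ vanishes, then so does $\mathcal S(\Lambda_w,\Lambda_w)$ for large $X$. Otherwise we use the fundamental lemma of the sieve \cite[Lemma~6.3]{IK}, with level $X^{1/4}$. For $q\leq X^{1/4}$, the number of $x\in\Z^n\cap X\B$ at which $q$ divides the product is $\varrho(q)\vol(\B)X^n+O(qX^{n-1})$. Therefore
$$
\mathcal S(\Lambda_w,\Lambda_w)=\bigl(1+O(e^{-\log X/(4\log w)})\bigr)\vol(\B)\prod_{p<w}\beta_p+O(X^{-1/3}).
$$
Since $\prod_{p\geq w}\beta_p=1+O(w^{-1/2})$, the asymptotic formula follows from \eqref{E:swap1} and \eqref{E:swap2}.

Finally, we remove proper prime powers. Some $|L_j(x)|$ is such a power for $O(X^{n-1/2})$ points $x$. Some $|t_i|$ is such a power for $O(X^{D-1})$ of the values $t$ that occur. By \eqref{E:moment} and Parseval's identity, $\sum_tN(1;t)^2\ll X^{2n-D}$. By the Cauchy--Schwarz inequality, these $t$ also account for only $O(X^{n-1/2})$ points. This proves the last assertion of the theorem. \qed

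\subsection{Proof of Theorem~\ref{th:fibres}}
Let $Y_p$ be the set of $x\in\Z_p^n$ at which all the $L_j$ are units. We may assume that every $Y_p$ is nonempty. Let $\A=\R^R\times\prod_p\Z_p^R$, with the product of Lebesgue measure and the Haar probability measures. Embed $\Z^R$ in $\A$ by
$$
\iota(t)=\bigl((t_iX^{-d_i})_i,(t)_p\bigr).
$$
For $h\in C_c(\A)$ we have $X^{-D}\sum_th(\iota(t))\to\int h$ as $X\to\infty$. If $t$ satisfies the local conditions of the theorem, then $\iota(t)$ lies within $O(1/X)$, in the real coordinates, of the compact set
$$
\mathcal K=P^*(\B)\times\prod_pP(Y_p).
$$
Put $\cN(t)=X^{D-n}N(\Lambda;t)$. We show that $\cN$ is well approximated by a density on $\A$ that is positive almost everywhere on $\mathcal K$.

\medskip
\noindent\emph{The limit measure.}
Let $\nu_\infty$ be the image under $P^*$ of Lebesgue measure on $\B$. Let $\nu_p$ be the image under $P$ of $(1-1/p)^{-m}$ times Haar measure on $Y_p$. By finite complexity, $\nu_p$ has mass $1+O(p^{-2})$. Thus $\nu=\nu_\infty\times\prod_p\nu_p$ is a finite nonzero measure.

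For fixed $z$, the function $\Lambda_z$ is periodic. Hence the measures $X^{-n}\sum_tN(\Lambda_z;t)\delta_{\iota(t)}$ converge weakly to the product obtained from $\nu$ on replacing $\nu_p$, for $p\geq z$, by the image of Haar measure on $\Z_p^n$. These products converge weakly to $\nu$ as $z\to\infty$. By Proposition~\ref{P:compare},
\begin{equation}\label{E:weak}
X^{-D}\sum_t\cN(t)\delta_{\iota(t)}\longrightarrow\nu\quad\text{weakly}.
\end{equation}

\medskip
\noindent\emph{Almost invariance.}
Let $\varepsilon>0$. We claim that there is an open neighbourhood $\mathcal U$ of $0$ in $\A$ such that, for large $X$,
\begin{equation}\label{E:shift}
X^{-D}\sum_t|\cN(t+u)-\cN(t)|\leq\varepsilon\qquad\text{whenever }\iota(u)\in\mathcal U.
\end{equation}
By Proposition~\ref{P:compare}, it suffices to prove this with $\Lambda_z$ in place of $\Lambda$, for a large fixed $z$. With $z$ fixed, we may then replace ${\bf 1}_\B$ by a function $\phi\in C_c^\infty(\R^n)$ that is close to it in $L^1$. Finally, we expand the periodic weight into finitely many characters $e(\theta\cdot x)$. By the Cauchy--Schwarz inequality and Parseval's identity, it is now enough to make
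$$
X^D\int_{\T^R}|S_\theta(\alpha)|^2\,|e(\alpha\cdot u)-1|^2\,d\alpha
$$
arbitrarily small.

Let $Q$ be a large integer. Outside $\M(Q)$ we have $|S_\theta|\ll1/Q$ by Lemma~\ref{L:Weyl}, so by \eqref{E:moment} this range contributes $O(Q^{-1/2})$. If $u\in Q!\,\Z^R$ and $|u_i|<Q^{-2}X^{d_i}$ for all $i$, then $|e(\alpha\cdot u)-1|\ll1/Q$ on $\M(Q)$, and this range contributes $O(Q^{-2})$. The conditions on $u$ say that $\iota(u)$ lies in a fixed neighbourhood of $0$, so the claim is proved.

Let $\chi\in C_c(\A)$ be a probability density supported in $\mathcal U$. Every point of $\mathcal U$ is a limit of points $\iota(u)$ as $X\to\infty$. So by \eqref{E:weak} and \eqref{E:shift}, translation by a point of $\mathcal U$ moves $\nu$ by at most $\varepsilon$ in total variation. The same is then true of convolution with $\chi$. Since $\varepsilon$ is arbitrary, $\nu$ has a density $\sigma\in L^1(\A)$, and
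\begin{equation}\label{E:smooth}
\norm{\sigma-\sigma*\chi}_{L^1(\A)}\leq\varepsilon.
\end{equation}
By \eqref{E:weak}, the functions $a\mapsto X^{-D}\sum_t\cN(t)\chi(a-\iota(t))$ converge uniformly to $\sigma*\chi$, and they are supported in a fixed compact set. Averaging \eqref{E:shift} against $\chi$ therefore gives
\begin{equation}\label{E:strong}
\limsup_{X\to\infty}X^{-D}\sum_t|\cN(t)-\sigma*\chi(\iota(t))|\leq\varepsilon.
\end{equation}

\medskip
\noindent\emph{Positivity.}
We claim that $\sigma>0$ almost everywhere on $\mathcal K$. The factors $\nu_\infty$ and $\nu_p$ are absolutely continuous, because $\nu$ is. Let $\sigma_\infty$ and $\sigma_p$ be their densities, normalized to have integral $1$.

The critical values of $P$ lie in a proper subvariety, and so form a null set in $\Z_p^R$. Near any other point of $P(Y_p)$, the implicit function theorem shows that $\nu_p$ dominates a positive multiple of Haar measure. So $\sigma_p>0$ almost everywhere on $P(Y_p)$. In the same way, $\sigma_\infty>0$ almost everywhere on the image under $P^*$ of the interior of $\B$. This image is semialgebraic, so it differs from its closure $P^*(\B)$ by a null set.

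By martingale convergence, $\sigma=\nu(\A)\,\sigma_\infty\prod_p\sigma_p$ almost everywhere. Consider the event that $\prod_{p>y}\sigma_p$ converges to a nonzero limit for some $y$. It is a tail event in $\prod_p\Z_p^R$, and it has positive measure because $\nu\neq0$. By Kolmogorov's zero-one law it has full measure. On this event, $\sigma$ is positive wherever all its factors are, and the claim follows.

\medskip
\noindent\emph{Conclusion.}
Let $\mathcal T$ be the set of $t$ that satisfy the local conditions but have no solution of the required kind. For these $t$, every term of $\cN(t)$ involves a proper prime power, so $\sum_{t\in\mathcal T}\cN(t)=o(X^D)$.

Fix $\lambda>0$. By \eqref{E:strong}, at most $(\varepsilon/\lambda+o(1))X^D$ elements of $\mathcal T$ have $\sigma*\chi(\iota(t))>\lambda$. For the other elements, $\iota(t)$ lies in any prescribed neighbourhood of the compact set $\{a\in\mathcal K\colon\sigma*\chi(a)\leq\lambda\}$ once $X$ is large. Using \eqref{E:smooth} to bound the measure of this set, we get
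$$
\limsup_{X\to\infty}\frac{\#\mathcal T}{X^D}\leq\frac{2\varepsilon}{\lambda}+\operatorname{meas}\{a\in\mathcal K\colon\sigma(a)\leq2\lambda\}.
$$
The right side tends to $0$ when we let $\varepsilon\to0$ and afterwards $\lambda\to0$. This proves Theorem~\ref{th:fibres}. \qed

\end{document}
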